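\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem-A}{Theorem A}
\newtheorem*{theorem-B}{Theorem B}
\newtheorem*{theorem-C}{Theorem C}
\newtheorem*{theorem-D}{Theorem D}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\g{\mathfrak g}\def\h{\mathfrak h}\def\frl{\mathfrak l}
\def\fra{\mathfrak a}\def\n{\mathfrak n}\def\hg{\hat{\mathfrak g}}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\V{\mathbb V}\def\OO{\mathbb O}
\def\cW{\mathcal W}\def\cO{\mathcal O}\def\cA{\mathcal A}
\def\cF{\mathcal F}\def\cX{\mathcal X}\def\cS{\mathcal S}\def\cC{\mathcal C}
\def\bP{\mathbf P}\def\bL{\mathbf L}\def\eW{\tilde W}
\def\Fl{\mathcal F\ell}\def\Hf{H^{\mathrm{fin}}}
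\DeclareMathOperator{\Adm}{Adm}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}

\title[Admissible $\mathcal W$-algebras and affine Springer fibres]{Admissible $\mathcal W$-algebras and affine Springer fibres for arbitrary nilpotent elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Kac--Roan--Wakimoto and Arakawa on the minus Drinfeld--Sokolov reduction for nilpotent elements of standard Levi type, on the whole category $\cO$ at any noncritical level. This makes unconditional the bijection of Shan--Xie--Yan between simple modules of $\cW$-algebras and fixed points in affine Spaltenstein varieties. We then remove the other hypotheses of that bijection. For every admissible level and every nilpotent element, we show that the reduction of the simple affine vertex algebra is simple or zero. We classify its simple highest weight modules by fixed points in an affine Springer fibre, and we compute their characters and modular transformations.
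\end{abstract}

\maketitle

\section*{Introduction}

Mirror symmetry for four-dimensional superconformal theories predicts that the simple modules of certain vertex algebras are counted by fixed points in moduli spaces of wild Higgs bundles. Shan, Xie and Yan \cite{SXY} made this precise using affine Springer fibres for the Langlands dual group. Their results on $\cW$-algebras have four hypotheses:
\begin{itemize}
\item the level is boundary principal admissible;
\item the nilpotent element $f$ is regular in a Levi subalgebra;
\item $f$ has a good even grading;
\item a conjecture on the minus reduction $\Psi$ holds \cite[Conjecture 3.1]{SXY}.
\end{itemize}
In this paper we prove the conjecture and remove the other three hypotheses.

Let $\g$ be a simple Lie algebra, $f\in\g$ any nilpotent element, and $\frl$ a minimal Levi subalgebra containing $f$, with Weyl group $W_\frl$. Let $\cW_k$ be the Drinfeld--Sokolov reduction of the simple affine vertex algebra $L_k$. Modules over $\cW_k$ are Ramond twisted when the grading is not even.

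\begin{theorem-A}[Theorem \ref{thm:conj}]
Let $f$ be regular in $\frl$ and $k\ne-h^\vee$. Then $\Psi$ is exact on the category $\cO$ of level $k$. The module $\Psi L(\lambda)$ is simple if $\lambda$ is antidominant for $\frl$, and is zero otherwise. Two such simple modules are isomorphic if and only if the weights lie in the same dot orbit of $W_\frl$.
\end{theorem-A}

The conjecture goes back to \cite{FKW,KRW}. It was known for principal $f$ \cite{A1,DR}, and in exceptional cases \cite{AvE2}. For good even gradings, Arakawa \cite{A2} proved exactness and almost irreducibility on a parabolic subcategory of $\cO$, which in general does not contain all admissible modules.

From now on, $k$ is any admissible level and $f$ is arbitrary.

\begin{theorem-B}[Theorem \ref{thm:simple}]
For the Dynkin grading, the vertex algebra $\cW_k$ is simple or zero.
\end{theorem-B}

This is the admissible case of a conjecture in \cite{KRW,KW08}; see \cite{A2,AvE2} for earlier cases and \cite{SYZ} for a recent use of the conjecture.

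In Section \ref{s:fixed} we attach to $k$ and $\frl$ a parahoric affine Springer fibre $\Fl_\gamma^\frl$, with an action of a diagonalisable group $D$. We also define a finite set $P_k$ of dominant weights and a finite group $\Omega_k$. At boundary levels $P_k$ is a point. At a fixed point $z$, the reduction of $\gamma$ determines a reflection subgroup $W_z\subset W_\frl$, and hence a nilpotent orbit $\OO_z\subset\frl$. Let $\mathcal B_f$ be the Springer fibre of $f$ in $\frl$.

\begin{theorem-C}[Theorem \ref{thm:class} and Corollary \ref{cor:fixed}]
There is a natural map from the set of simple highest weight $\cW_k$-modules to
\[\big((\Fl_\gamma^\frl)^D\times P_k\big)/\Omega_k .\]
The fibre over $(z,\lambda)$ has $\dim\Hom_{W_z}(\sgn,H^*(\mathcal B_f))$ elements if $f\in\OO_z$, and is empty otherwise. If $f$ is regular in $\frl$, the map is a bijection onto the part given by the affine Spaltenstein variety.
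\end{theorem-C}

Finally, let $\V$ be the span of the admissible characters of level $k$. Let $\cS_f$ be the Springer representation of $W_\frl$ attached to $f$ and the trivial local system, realised in harmonic polynomials.

\begin{theorem-D}[Theorems \ref{thm:char} and \ref{thm:mod}]
There is an explicit linear map $\Theta$ from $(\cS_f\otimes\V)^{\sgn}$ to functions. It is $SL(2,\Z)$-equivariant up to an explicit character of this group. The character of each simple highest weight $\cW_k$-module is an explicit element of its image. These characters span the image if $f$ is regular in $\frl$, or if $f$ is distinguished in $\g$ and lies in the open orbit of the associated variety of $L_k$.
\end{theorem-D}

For principal and simply laced subregular $f$, the modules and their modular transformations were found in \cite{FKW,A4,AvE2}. Arakawa, van Ekeren and Li \cite{AvEL} recently proved that admissible $\cW$-algebras of standard Levi type are stably rational, and that their trace functions span a Jacobi invariant space. Theorems B, C and D have no restriction on $f$.

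Our main tool is that reduction commutes with parabolic induction and coinduction of \emph{arbitrary} modules over a Levi subalgebra. Comparing Verma and dual Verma modules is Arakawa's strategy \cite{A1,A2}. Allowing arbitrary modules makes the dual statement a matter of linear duality, and it admits Whittaker modules, in the spirit of Raskin's affine Skryabin theorem \cite{R}. Theorem B also uses Arkhipov's twisting functors. Theorem C rests on the work of Losev and Bezrukavnikov--Losev on finite $W$-algebras. The polynomials in Theorem D are Joseph's Goldie rank polynomials.

We do not prove Theorem B at non-admissible levels. Also, Theorem D concerns characters, and not trace functions with insertions. So it does not determine the full $S$-matrix when characters are linearly dependent.

\section{Admissible weights and fixed points}\label{s:fixed}

\subsection{Notation}
Let $\h\subset\g$ be a Cartan subalgebra of dimension $\ell$, with roots $\Phi$, root lattice $Q$ and Weyl group $W$. Let $\theta$ and $\theta_s$ be the highest root and the highest short root, with $(\theta,\theta)=2$, and let $r^\vee$ be the lacing number. Let $\hg$ be the untwisted affine algebra, with central element $c$, real coroots $\hat\Phi^\vee$ and extended Weyl group $\eW$. We assume $\kappa:=k+h^\vee\neq0$, and identify weights of level $k$ with their restrictions to $\h$.

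Fix a good grading $\g=\bigoplus_{j\in\frac12\Z}\g_j$ for $f$, given by $x\in\h$ with $[x,f]=-f$. We arrange that $\h^f=\{h\in\h\mid[h,f]=0\}$ is a Cartan subalgebra of the reductive centraliser of $f$. Its centraliser is $\frl$. The element $f$ is distinguished in $\frl$, so the grading of $\frl$ is integral. Write $\OO_f$ for the orbit of $f$ in $\frl$.

Fix a real $\xi\in\h^f$ with centraliser $\frl$. As in \cite{KW08}, we choose $\Phi_+$ to contain the roots with $\alpha(\xi)>0$ and the roots of $\frl$ with $\alpha(x)<0$. Thus $\frl$ is a standard Levi subalgebra, as is needed for the parahoric subgroup of \cite{SXY}.

\subsection{Admissible weights}
Let $\kappa=p/u$ with $p,u$ coprime positive integers. Put $\theta_k=\theta$ if $(u,r^\vee)=1$, and $\theta_k=\theta_s$ otherwise. The level $k$ is admissible if $p>\langle\rho,\theta_k^\vee\rangle$. In this case the integral coroots of the vacuum weight have the base
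\[\Pi_k=\{uc-\theta_k^\vee,\ \alpha_1^\vee,\dots,\alpha_\ell^\vee\}.\]
Let $P_k$ be the set of dominant integral $\lambda$ with $\langle\lambda+\rho,\theta_k^\vee\rangle<p$, and set
\[\eW_k=\{w\in\eW\mid w\Pi_k\subset\hat\Phi_+^\vee\},\qquad
\Omega_k=\{w\in\eW\mid w\Pi_k=\Pi_k\}.\]
The simple highest weight module $L(\mu)$ is an $L_k$-module if and only if $\mu$ lies in
\[\Adm_k=\{w.\lambda\mid w\in\eW_k,\ \lambda\in P_k\},\]
by \cite{A5}. The associated variety of $L_k$ is the closure of a nilpotent orbit $\OO_k$ \cite{A3}.

For $\mu\in\Adm_k$, let $[\mu]$ be the set of admissible weights in $W_\frl.\mu$. Let $\Phi_\mu$ be the set of roots $\alpha$ of $\frl$ with $\langle\mu,\alpha^\vee\rangle\in\Z$, and let $W_\mu$ be its Weyl group. Put
\[\pi_\mu=\prod_{\alpha\in\Phi_\mu\cap\Phi_+}\alpha^\vee .\]
The polynomial $\pi_\mu$ generates the Springer representation of $W_\frl$ attached to a nilpotent orbit $\OO_\mu\subset\frl$ and the trivial local system \cite{J}. In our convention, the regular orbit corresponds to the trivial representation.

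\subsection{The affine Springer fibre}
Let $G^\vee$ be the Kac--Moody group with real roots $\hat\Phi^\vee$ considered in \cite[Section 1]{SXY}, with maximal torus $T^\vee$. Let $\bP$ be the standard parahoric subgroup whose Levi factor has the coroots of $\frl$ as its roots. The $T^\vee$-fixed points of $G^\vee/\bP$ are indexed by $\eW/W_\frl$. Set
\[\gamma=\sum_{\alpha\in\Pi_k}e_\alpha,\qquad
\Fl_\gamma^\frl=\{g\bP\mid\Ad_{g^{-1}}\gamma\in\Lie\bP\}.\]
The \emph{reduction} of $\gamma$ at $g\bP$ is the image of $\Ad_{g^{-1}}\gamma$ in the Levi quotient. The affine Spaltenstein variety is the locus where it vanishes.

Let $D\subset T^\vee$ be the subgroup on which all elements of $\Pi_k$ agree. It preserves $\C\gamma$, so it acts on $\Fl^\frl_\gamma$. At boundary levels this is the $\C^\times$-action of \cite{SXY}. In general $D$ may be disconnected.

\begin{prop}\label{prop:fixed}
We have $(\Fl^\frl_\gamma)^D=\{w^{-1}\bP\mid w\in\eW_k\}$, and there is a bijection
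\[\big((\Fl^\frl_\gamma)^D\times P_k\big)/\Omega_k\to\{[\mu]\mid\mu\in\Adm_k\},
\qquad(w^{-1}\bP,\lambda)\mapsto[w.\lambda].\]
Here $\omega\in\Omega_k$ sends $(w^{-1}\bP,\lambda)$ to $(\omega w^{-1}\bP,\omega.\lambda)$. The roots occurring in the reduction of $\gamma$ at $w^{-1}\bP$ form a base of $\Phi^\vee_{w.\lambda}$.
\end{prop}

\begin{proof}
A character which is trivial on $D$ is an integral combination of $\Pi_k$ whose coefficients add up to zero. A real coroot in $\Z\Pi_k$ is integral for the vacuum weight, so its coefficients all have the same sign. Hence no real coroot is trivial on $D$, and $D$ has the same fixed points as $T^\vee$ in each Schubert cell.

The point $w^{-1}\bP$ lies in $\Fl^\frl_\gamma$ if and only if every element of $w\Pi_k$ is positive or is a coroot of $\frl$. Those of the second kind are linearly independent, so some element of $W_\frl$ makes them all positive. It keeps the others positive. This proves the first claim.

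The map is clearly well defined and surjective. Suppose that $w'.\lambda'=vw.\lambda$ with $v\in W_\frl$. Then $w'\Pi_k$ and $vw\Pi_k$ are both the base of the integral coroots on which this weight, shifted by $\hat\rho$, is positive. So $\omega=w'^{-1}vw$ lies in $\Omega_k$ and $\lambda'=\omega.\lambda$. This proves injectivity.

Finally, a positive coroot in $\Phi^\vee_{w.\lambda}$ is a sum of elements of $w\Pi_k$. These are positive and $\frl$ is standard, so each summand is a coroot of $\frl$.
\end{proof}

For $z=w^{-1}\bP$ we put $W_z=W_{w.\lambda}$ and $\OO_z=\OO_{w.\lambda}$. Up to conjugacy they depend only on $z$.

\section{Drinfeld--Sokolov reduction}

In this section $k$ is any noncritical level.

\subsection{The BRST complex}
Let $F$ be the vertex superalgebra generated by the fermions $\varphi_\alpha,\varphi^\alpha$ for $\alpha(x)>0$ and the bosons $\psi_\alpha$ for $\alpha(x)=\frac12$. The BRST differential $d$ of $C=V^k(\g)\otimes F$ is the zero mode of a field. So it acts on every $C$-module, and the cohomology is a module over $\cW^k=H(C,d)$.

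We recall the structure of $C$ from \cite[Sections 2 and 4]{KW04}. For $v\in\g$ there is a field $\hat J^v$, equal to the current $J^v$ plus an expression bilinear in the fermions. Up to signs,
\begin{equation}\label{eq:dphi}
d\varphi_\alpha=\hat J^{e_\alpha}+(f,e_\alpha)+\psi_\alpha,
\end{equation}
where $\psi_\alpha=0$ if $\alpha(x)\neq\frac12$. Consider the two families of fields
\[\cX^+=\{\varphi_\alpha,\ d\varphi_\alpha\},\qquad
\cX^-=\{\hat J^v\ (v\in\g_{\le0}),\ \varphi^\alpha,\ \psi_\alpha\}.\]
They have the following properties.
\begin{enumerate}
\item[(C1)] For each sign, the modes of $\cX^\pm$ and the scalars span a Lie superalgebra. The vertex subalgebra $C^\pm$ generated by $\cX^\pm$ is stable under $d$.
\item[(C2)] Each homogeneous $X\in\cX^-$ has conformal weight $\Delta(X)\ge\frac12$. The field $dX$ has the same weight. It is the sum of a term $d_0X$ linear in $\cX^-$, of derivatives, and of products of two fields of $\cX^-$. The cohomology of $d_0$ is $\{\hat J^v\mid v\in\g^f\}$.
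\item[(C3)] For $v$ in a homogeneous basis of $\g^f$, there is a cocycle $W^v\in C^-$ with the same conformal weight and $\h^f$-weight as $\hat J^v$. It equals $\hat J^v$ plus derivatives and products of at least two fields.
\end{enumerate}

\subsection{Induction and coinduction}\label{ss:ind}
Fix a real $y\in x+\h^f$, and put $\fra=\h\oplus\bigoplus_{\alpha(y)\in\Z}\g_\alpha$. This reductive algebra contains $f$. We assume that its grading by $x$ is integral, and put $\n=\fra_{>0}$.

Grade the modes of $C$ by conformal weight plus $(x-y)$-weight. Then $e_\alpha t^n$ has degree $-n-\alpha(y)$, and $d$ has degree zero. We speak of \emph{creation}, \emph{zero} and \emph{annihilation} modes when the degree is positive, zero and negative.

The zero modes of $\hg$ give a copy of $\fra$. The $\psi_\alpha$ have no zero modes, and those of the fermions generate the Clifford algebra $\mathrm{Cl}$ of $\n\oplus\n^*$. Let $\cF$ be the Fock module of $F$ generated by $\bigwedge\n^*$, on which the annihilation modes vanish. Its graded pieces are finite dimensional. For a smooth $\hg$-module $M$ of level $k$, put
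\[H(M)=H^\bullet(M\otimes\cF,d).\]

For an \emph{arbitrary} $\fra$-module $N$, let $\Ind N$ be the $\hg$-module of level $k$ induced from $N$, with the annihilation modes acting on $N$ by zero. Let $\Coind N$ be the corresponding graded coinduced module. Let $L(N)$ be the image of the canonical map $\Ind N\to\Coind N$.

After tensoring with $\cF$, each of these three modules has the lowest degree piece $T=N\otimes\bigwedge\n^*$. The restriction of $d$ to $T$ is the Chevalley differential twisted by the character $\chi=(f,\cdot)$ of $\n$. Its cohomology
\[\Hf(N)=H^\bullet(\n,N\otimes\C_\chi)\]
is a module over the finite $W$-algebra $U(\fra,f)=H(U(\fra)\otimes\mathrm{Cl})$; see \cite{DSK}.

\begin{prop}\label{prop:pbw}
\begin{enumerate}
\item[(a)] Let $S$ be the span of the ordered monomials in the creation modes of the $W^v$. The action map $S\otimes\Hf(N)\to H(\Ind N)$ is an isomorphism.
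\item[(b)] $H(\Coind N)$ lies in the same cohomological degrees as $\Hf(N)$. Each of its nonzero $\cW^k$-submodules meets $\Hf(N)$ nontrivially.
\item[(c)] The operators of degree zero of $\cW^k$ act on $\Hf(N)$ through a surjection onto $U(\fra,f)$ which does not depend on $N$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $U^\pm$ be the enveloping algebra of the creation modes of $\cX^\pm$. Filter $\Ind N\otimes\cF$ by the PBW filtration of $\Ind N$. On the associated graded space, the creation modes of $\hat J^v$ and $d\varphi_\alpha$ act as those of $J^v$ and $J^{e_\alpha}$. Therefore the action map
\[U^+\otimes U^-\otimes T\to\Ind N\otimes\cF\]
is bijective. By (C1), the subspace $T^-=U^-T$ is a $C^-$-submodule, and it is stable under $d$. So $\Ind N\otimes\cF\simeq U^+\otimes T^-$ as complexes. The creation modes of $\cX^+$ span an acyclic complex, hence $H(U^+)=\C$. It remains to compute $H(T^-)$.

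Define the \emph{size} of a monomial $X^1_{n_1}\cdots X^s_{n_s}t$ in creation modes of $\cX^-$, with $t\in T$, to be $\sum_i(\Delta(X^i)-\frac14)$. Filter $T^-$ by size. This filtration is finite in each degree.

The bracket of modes of $X$ and $Y$ is a combination of scalars and of modes of fields of weight at most $\Delta(X)+\Delta(Y)-1$. By induction on $s$, \emph{any} mode of $X$ raises the size by at most $\Delta(X)-\frac14$, and the creation modes supercommute on $\operatorname{gr}T^-$. It follows that a mode of a derivative, or of a product of at least two fields, of total weight $\Delta$ raises the size by less than $\Delta-\frac14$.

By (C2), $d$ preserves the filtration. The complex $\operatorname{gr}T^-$ is the tensor product of $T$ with the symmetric algebra on the creation modes, the latter with differential $d_0$. Its cohomology is the tensor product of $\Hf(N)$ with the symmetric algebra on the creation modes of $\hat J^v$, $v\in\g^f$. By (C3), the cocycles $W^{v_1}_{n_1}\cdots W^{v_s}_{n_s}t$ lift a basis of this cohomology, as $t$ runs over cocycles representing a basis of $\Hf(N)$. So they give a basis of $H(T^-)$.

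(b) The proof of (a) applies to right modules, with creation and annihilation modes exchanged. Each graded piece of $\Coind N\otimes\cF$ is the tensor product of $N$ with a finite dimensional space. So the graded linear dual of $\Coind N\otimes\cF$ is the right module induced from $T^*$. Hence the graded dual of $H(\Coind N)$ is obtained freely from $\Hf(N)^*$ by ordered monomials in the annihilation modes of the $W^v$. This gives the first claim. It also shows that every nonzero vector of $H(\Coind N)$ is sent to a nonzero vector of $\Hf(N)$ by such a monomial.

(c) An operator of degree zero built from cocycles of $C$ acts on $T$ by a cocycle of $U(\fra)\otimes\mathrm{Cl}$ which does not depend on $N$. Now apply the proof of (a) to the complex $U(\fra)\otimes\mathrm{Cl}$, with zero modes in place of creation modes. The filtration by size is bounded below and exhaustive. We find that the ordered monomials in the zero modes of $W^v$, $v\in\fra^f$, form a basis of $U(\fra,f)$.
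\end{proof}

\subsection{Exactness}
Let $\cA$ be one of the following classes of $\fra$-modules.
\begin{enumerate}
\item[(W)] The Whittaker modules, on which $\n$ acts locally nilpotently after the twist by $\chi$. Here $\Hf$ lies in degree $i_0=0$. It is an equivalence with the category of $U(\fra,f)$-modules (Skryabin, see \cite{GG}). We denote its inverse by $\Wh$.
\item[(O)] The modules which are semisimple over $\h$ and locally finite over $\fra_{\le0}$. Here $\Hf$ lies in degree $i_0=\dim\n$. This is due to Kostant \cite{K} for regular $f$ and to Matumoto \cite{M} in general; see also \cite{A2}.
\end{enumerate}
Both classes are stable under subquotients, direct sums, and tensor products with finite dimensional weight modules. Let $\hat\cA$ be the category of graded $\hg$-modules $M=\bigoplus_{r\in\mathbb R}M_r$ of level $k$ such that all $M_r$ lie in $\cA$, and only finitely many are nonzero below any given degree.

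\begin{thm}\label{thm:exact}
For $M\in\hat\cA$, we have $H^i(M)=0$ for $i\neq i_0$. In particular, $H$ is exact on $\hat\cA$.

For $N\in\cA$, the module $H(L(N))$ is generated by its lowest piece $\Hf(N)$, and each nonzero submodule meets $\Hf(N)$ nontrivially. So $H(L(N))$ is zero if $\Hf(N)$ is zero, and is simple if $\Hf(N)$ is simple over $U(\fra,f)$.
\end{thm}

\begin{proof}
Let $\hat{\mathfrak p}\subset\hg$ be spanned by the zero and annihilation modes, and put $M'=U(\hg)\otimes_{U(\hat{\mathfrak p})}M$. This module lies in $\hat\cA$. It has a filtration, finite in each degree, whose quotients are shifts of the $\Ind M_r$. By Proposition \ref{prop:pbw}(a), $H^i(M')=0$ for $i\ne i_0$.

Let $K$ be the kernel of the surjection $M'\to M$. Then $H^i(M)\simeq H^{i+1}(K)$ for $i>i_0$. The lowest degree of $K$ exceeds that of $M$ by at least the smallest degree of a creation mode. Iterating, we find that $H^i(M)$ vanishes in every degree for $i>i_0$.

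Dually, $M$ embeds into the module coinduced from its restriction to the zero and creation modes. This module is filtered by shifts of the $\Coind M_r$. The same argument, with Proposition \ref{prop:pbw}(b), gives the vanishing for $i<i_0$.

By exactness, $H(L(N))$ is a quotient of $H(\Ind N)$ and a submodule of $H(\Coind N)$. The remaining claims follow from Proposition \ref{prop:pbw}.
\end{proof}

\subsection{The minus reduction}\label{ss:minus}
Since $\frl$ is standard and integrally graded, there is $y_0\in x+\h^f$ on which all roots are integers. Take $y=y_0+\varepsilon\xi$ with $\varepsilon>0$ small. Then $\fra=\frl$.

For a $\hg$-module $M$, let $M^{y_0}$ be its spectral flow, on which $e_\alpha t^n$ acts as $e_\alpha t^{n+\alpha(y_0)}$ does on $M$. The flow identifies $\hat{\mathfrak p}$ with the standard parabolic subalgebra of $\hg$ with Levi factor $\frl$. The \emph{minus reduction} is
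\[\Psi(M)=H(M^{y_0}).\]
For a good even grading we may take $y_0=x$, and this is the usual definition. In general we twist the action of $\cW^k$ by the current $y_0-x\in\h^f$, using Li's operator. This invertible operation turns $\Psi(M)$ into the Ramond twisted module of \cite{KW08}, graded by $L_0-\varepsilon\xi$ up to a constant.

When we apply $\Psi$, the symbols $\Ind N$ and $L(N)$ refer to the modules before the flow. Thus $L(\lambda)=L(L_\frl(\lambda))$, where $L_\frl(\lambda)$ is the simple highest weight $\frl$-module. We call $\lambda$ \emph{antidominant for $\frl$} if $\langle\lambda+\rho,\alpha^\vee\rangle\notin\Z_{>0}$ for all positive roots $\alpha$ of $\frl$.

\begin{thm}\label{thm:conj}
Assume that $f$ is regular in $\frl$.
\begin{enumerate}
\item[(a)] On the category $\cO$ of level $k$, the cohomology $\Psi$ lies in a single degree, and $\Psi$ is exact.
\item[(b)] $\Psi L(\lambda)$ is simple if $\lambda$ is antidominant for $\frl$, and is zero otherwise.
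\item[(c)] For $\lambda,\lambda'$ antidominant for $\frl$, we have $\Psi L(\lambda)\simeq\Psi L(\lambda')$ if and only if $\lambda'\in W_\frl.\lambda$.
\end{enumerate}
\end{thm}

\begin{proof}
Here $\frl_{\le0}$ is the standard Borel subalgebra of $\frl$. So the flow of a module in $\cO$ lies in $\hat\cA$ for the class (O), and (a) follows from Theorem \ref{thm:exact}.

By Kostant's results \cite{K} (see also \cite{A1}), $U(\frl,f)$ is the centre of $U(\frl)$. The space $\Hf(L_\frl(\lambda))$ is one dimensional if $\lambda$ is antidominant for $\frl$, and is zero otherwise. This gives (b).

A simple graded module is determined by the action of the operators of degree zero on its lowest piece. By Proposition \ref{prop:pbw}(c), this action is equivalent to the central character of $L_\frl(\lambda)$. This gives (c).
\end{proof}

An admissible weight $\mu$ is antidominant for $\frl$ exactly when $\Phi_\mu=\emptyset$. So Theorem \ref{thm:conj} contains \cite[Conjecture 3.1]{SXY}.

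\section{$\cW$-algebras}

From now on $k$ is admissible and $f$ is arbitrary. The cohomology of $L_k\otimes F$ lies in degree zero \cite{A3}. It is the quotient $\cW_k$ of $\cW^k$.

\subsection{Simplicity}

\begin{thm}\label{thm:simple}
For the Dynkin grading, $\cW_k$ is simple or zero.
\end{thm}

\begin{proof}
Assume $\cW_k\neq0$. In this proof only, choose the positive roots so that $x$ is dominant. We will replace $L_k$ by a module to which Theorem \ref{thm:exact} applies with $y=x$.

By \cite{A3}, $f$ lies in $\overline{\OO}_k$. If $(u,r^\vee)=1$, this means $(\operatorname{ad}f)^{2u}=0$, so $\theta(x)<u$. Otherwise it means that $f^{2u/r^\vee}$ kills the representation of highest weight $\theta_s$. Then $\theta_s(x)<u/r^\vee$ and $\theta(x)\le2\theta_s(x)<u$. Let $\Lambda$ be the vacuum weight plus $\hat\rho$. In both cases the roots
\begin{equation}\label{eq:walls}
\beta=\alpha-n\delta,\qquad\alpha\in\Phi_+,\quad0<n<\alpha(x),
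\end{equation}
are not integral for $\Lambda$, because $u$ does not divide $2n/(\alpha,\alpha)$.

View real roots as affine functions on the real Cartan subalgebra. Each alcove $\cC$ defines a Borel subalgebra of $\hg$, with Weyl vector $\rho_\cC$. Choose a minimal gallery $\cC_0,\dots,\cC_m$ from the fundamental alcove to the alcove containing $(1-\varepsilon)x+\varepsilon^2\rho^\vee$, for $\varepsilon>0$ small. It crosses exactly the walls \eqref{eq:walls}. So all $\cC_i$ have the same positive integral roots, and $\Lambda$ is regular dominant for each of them. Let $M_i$ be the simple module of highest weight $\Lambda-\rho_{\cC_i}$ for $\cC_i$. Then $M_0=L_k$.

Let $\beta=\alpha-n\delta$ be the wall between $\cC_{i-1}$ and $\cC_i$, and let $e_\beta=e_\alpha t^{-n}$. The root $-\beta$ is simple for $\cC_{i-1}$ and is not integral. So $M_{i-1}=\C[e_\beta]\otimes K$, where $K$ is the kernel of $e_{-\beta}$. The localisation $M_{i-1}[e_\beta^{-1}]$ is a smooth $\hg$-module. Its quotient by $M_{i-1}$ has character
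\[\ch K\cdot\sum_{j\ge1}e^{-j\beta},\qquad\text{where }\ch K=(1-e^\beta)\ch M_{i-1}.\]
We have $\rho_{\cC_i}=\rho_{\cC_{i-1}}+\beta$. So the Kac--Wakimoto formula \cite{KW88}, applied to both alcoves, shows that this is $\ch M_i$. Hence there is an exact sequence
\[0\to M_{i-1}\to M_{i-1}[e_\beta^{-1}]\to M_i\to0.\]

We claim that $M_{i-1}[e_\beta^{-1}]\otimes F$ is acyclic. Since $\alpha(x)>1$, formula \eqref{eq:dphi} shows that $e_\beta+B$ is the bracket of $d$ with a mode of $\varphi_\alpha$, where $B$ is a mode of a fermionic bilinear. The operator $B$ commutes with $e_\beta$. It is locally nilpotent: it raises the energy by $n$ and the weight by $\alpha$, while the energy in the fermionic Fock space grows at least quadratically with the weight. So $e_\beta+B$ is invertible and homotopic to zero, which proves the claim.

Thus $\cW_k\simeq H(M_m\otimes F,d)$ as $\cW^k$-modules, up to a shift of cohomological degree.

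Now take $y=x$ in Section \ref{ss:ind}, so that $\fra=\bigoplus_{j\in\Z}\g_j$. The Fock module $\cF$ is isomorphic to $F$, since their polarisations differ by finitely many fermionic modes. The annihilation modes and $\fra_{<0}$ are positive for $\cC_m$. The simple roots of $\g_0$ are simple for $\cC_m$, and $\Lambda$ takes the value $1$ on their coroots, so $M_m$ is integrable over $\g_0$. Therefore $M_m=L(N)$ for some $N$ in the class (O).

By Theorem \ref{thm:exact}, every nonzero submodule of $\cW_k$ meets its lowest $L_0$-eigenspace. This space is spanned by the vacuum.
\end{proof}

\subsection{Representations}
We return to the setting of Section \ref{ss:minus}. The Ramond Zhu algebra of $\cW^k$ is $U(\g,f)$ \cite{DSK}. A simple Ramond twisted module of positive energy is called \emph{highest weight} if its lowest $L_0$-eigenspace lies in the category $\cO$ of $U(\g,f)$ defined by $\xi$ \cite{BGK}. Let $\Irr(\cW_k)$ be the set of isomorphism classes of all simple highest weight $\cW_k$-modules. If $f$ is distinguished in $\g$, these are the simple modules with finite dimensional $L_0$-eigenspaces.

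For a finite dimensional simple $U(\frl,f)$-module $E$, put
\[\bL(E)=\Psi\big(L(\Wh E)\big).\]
By Theorem \ref{thm:exact} for the class (W), this is a simple highest weight $\cW^k$-module with lowest piece $E$. Different $E$ give non-isomorphic modules.

For $\mu\in\Adm_k$, let $J_\mu\subset U(\frl)$ be the annihilator of $L_\frl(\mu)$. Since $\mu$ is regular dominant, $J_\mu$ is the maximal ideal with this central character. So $J_\mu=J_{\mu'}$ if and only if $[\mu]=[\mu']$. Let $\Irr(\mu)$ be the set of those $E$ for which $\Wh E$ has annihilator $J_\mu$.

For a simple $\frl$-module $N$, let $L_\g(N)$ be the simple $\g$-module with $\xi$-highest space $N$. We use three known results.
\begin{enumerate}
\item[(R1)] Write the Zhu algebra of $L_k$ as $U(\g)/I_k$. Then the Ramond Zhu algebra of $\cW_k$ is $U(\g,f)/(I_k)_\dagger$, where $I\mapsto I_\dagger$ is the reduction of ideals \cite[Theorem 8.1]{A4}.
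\item[(R2)] The simple objects in the category $\cO$ of $U(\g,f)$ are in bijection with the modules $L_\g(\Wh E)$. An object is killed by $I_\dagger$ if and only if the corresponding $\g$-module is killed by $I$ \cite[Theorem 4.1]{L2}, \cite{L1}.
\item[(R3)] The associated variety of $J_\mu$ is $\overline{\OO}_\mu$ \cite{J}. The set $\Irr(\mu)$ is empty unless $\OO_\mu=\OO_f$ \cite{L1}. In that case
\[|\Irr(\mu)|=\dim\Hom_{W_\mu}(\sgn,H^*(\mathcal B_f)).\]
This is the classification theorem of \cite{BL}, applied to the one-element two-sided cell attached to a maximal ideal.
\end{enumerate}

\begin{thm}\label{thm:class}
The map $E\mapsto\bL(E)$ is a bijection $\bigsqcup_{[\mu]}\Irr(\mu)\to\Irr(\cW_k)$.
\end{thm}

\begin{proof}
Let $N$ be a simple $\frl$-module. The lowest energy space of $L(N)$ is $L_\g(N)$. So $L(N)$ is an $L_k$-module if and only if $I_k$ kills $L_\g(N)$.

An element $a\in U(\g)$ kills $L_\g(N)$ if and only if the Harish-Chandra projection of $U(\g)aU(\g)$ to $U(\frl)$ kills $N$. This depends only on the annihilator of $N$. By Duflo's theorem, the latter is the annihilator of some $L_\frl(\mu)$. Hence $I_k$ kills $L_\g(N)$ if and only if the annihilator of $N$ is $J_\mu$ for some $\mu\in\Adm_k$.

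For $E\in\Irr(\mu)$, it follows that $L(\Wh E)$ is an $L_k$-module, so $\bL(E)$ is a $\cW_k$-module. Thus the map is well defined and injective. By Zhu's correspondence, (R1) and (R2), its target has the same cardinality as the set of $E$ such that $I_k$ kills $L_\g(\Wh E)$. We have just identified this set with the source, which is finite by (R3). So the map is bijective.
\end{proof}

\subsection{Matching with fixed points}

\begin{cor}\label{cor:fixed}
Sending $\bL(E)$, for $E\in\Irr(\mu)$, to $[\mu]$ defines a map
\[\Irr(\cW_k)\to\big((\Fl_\gamma^\frl)^D\times P_k\big)/\Omega_k.\]
Its fibre over $(z,\lambda)$ has $\dim\Hom_{W_z}(\sgn,H^*(\mathcal B_f))$ elements if $\OO_z=\OO_f$, and is empty otherwise.

If $f$ is regular in $\frl$, the map is a bijection onto the classes of pairs with $z$ in the affine Spaltenstein variety. Its inverse is $[\mu]\mapsto\Psi L(\mu)$.
\end{cor}

\begin{proof}
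The first part combines Proposition \ref{prop:fixed}, Theorem \ref{thm:class} and (R3). Let $f$ be regular in $\frl$. Then $\mathcal B_f$ is a point. We have $\OO_\mu=\OO_f$ if and only if $\Phi_\mu=\emptyset$, that is, if and only if the reduction of $\gamma$ vanishes. In this case $\Psi L(\mu)$ and $\bL(E)$ are simple with the same lowest piece.
\end{proof}

At a boundary level, $P_k=\{0\}$ and the quotient by $\Omega_k$ amounts to taking the neutral component \cite[proof of Theorem 1.3]{SXY}. So Theorem C of \cite{SXY} holds unconditionally, and so does the counting formula
\[|\Irr(\cW_k)|=\frac{u^{\ell-j}(u-m_1)\cdots(u-m_j)}{|W_\frl|}\]
of \cite[Corollary 3.5]{SXY}. Here $f$ is regular in $\frl$, and $m_1,\dots,m_j$ are the exponents of $W_\frl$. Moreover, the formula counts all simple highest weight modules, and not only those assumed to lie in the image of $\Psi$.

\begin{eg}
Suppose that $W_z$ is a parabolic subgroup. By \cite{BM}, $\OO_z$ is the corresponding Richardson orbit, and the fibre in Corollary \ref{cor:fixed} has as many elements as there are parabolic subalgebras of this type whose nilradical contains $f$.

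For instance, let $\g=G_2$, $\kappa=4/5$ and $f$ subregular. There are five classes $[\mu]$. One has $W_\mu=W$. For each of the two root lengths, two classes have $W_\mu$ of type $A_1$. The Springer fibre consists of one line of one type and three lines of the other type. So $\cW_k$ has $2\cdot1+2\cdot3=8$ simple highest weight modules.
\end{eg}

\section{Modularity}

\subsection{Characters}
Let $q=e^{2\pi i\tau}$, let $\eta$ be the Dedekind function, and put
\[\vartheta(s)=q^{1/8}(e^{\pi is}-e^{-\pi is})\prod_{n\ge1}(1-q^n)(1-e^{2\pi is}q^n)(1-e^{-2\pi is}q^n).\]
Define functions of $z\in\h$, respectively $z\in\h^f$, and $\tau$ by
\[R=\eta^\ell\prod_{\alpha\in\Phi_+}\frac{\vartheta(\alpha(z))}{\eta},\qquad
R_f=\eta^{\dim\frl^f}\prod_{\beta}\frac{\vartheta(\beta(z))}{\eta}.\]
Here $\beta$ runs over the weights of $\h^f$ in $\g^f$ with $\beta(\xi)>0$, counted with multiplicity.

Write $\mathbf e_\nu=e^{2\pi i(\nu+\rho)(z)}q^{|\nu+\rho|^2/2\kappa}$. For $\mu\in\Adm_k$, let $\hat W_\mu$ be its integral affine Weyl group. The normalised character $\ch_\mu$ of $L(\mu)$ satisfies \cite{KW88}
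\begin{equation}\label{eq:KW}
R\ch_\mu=\sum_{w\in\hat W_\mu}\sgn(w)\,\mathbf e_{w.\mu}.
\end{equation}
Recall that $\V$ is the space with basis $\{\ch_\mu\}$.

Let $N$ be a Whittaker $\frl$-module with the central character of $L_\frl(\nu)$, such that $\Hf(N)$ is finite dimensional. Up to constants independent of $N$, the operators $z\in\h^f$ and $L_0$ act on $\Hf(N)$ by $\nu(z)$ and $|\nu+\rho|^2/2\kappa$. So Proposition \ref{prop:pbw}(a) gives
\begin{equation}\label{eq:verma}
\ch\Psi(\Ind N)=\dim\Hf(N)\,\mathbf e_\nu/R_f .
\end{equation}
Here, as in \cite{KW08}, characters are normalised by a monomial which does not depend on the module.

Let $d_f=\dim\mathcal B_f$. The Springer representation $\cS_f$ consists of harmonic polynomials of degree $d_f$ on $(\h\cap[\frl,\frl])^*$. For $\pi\in\cS_f$, let $\partial_\pi$ be the constant coefficient differential operator in $z$ with $\partial_\pi\mathbf e_\nu=\pi(\nu+\rho)\mathbf e_\nu$. Define
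\[\Theta(\pi\otimes Z)=\frac{\partial_\pi(RZ)|_{z\in\h^f}}{R_f},\qquad\pi\in\cS_f,\ Z\in\V.\]

\begin{thm}\label{thm:char}
For $E\in\Irr(\mu)$, we have $\pi_\mu\in\cS_f$ and
\[\ch\bL(E)=\frac{\dim E}{|W_\mu|\,\pi_\mu(\mu+\rho)}\;\Theta(\pi_\mu\otimes\ch_\mu).\]
\end{thm}

\begin{proof}
The first claim follows from (R3). Put $N=\Wh E$ and $B=U(\frl)/J_\mu$. Let $\Gamma$ be the set of $\nu\in\mu+Q$ with $\langle\nu+\rho,\alpha^\vee\rangle>0$ for all $\alpha\in\Phi_\mu\cap\Phi_+$. Below, $V$ is a finite dimensional $\h$-semisimple $\frl$-module with weights in $Q$, and $M_\frl(\nu)$ is a Verma module.

\emph{Step 1: a formula for $L(N)$.}
For $\nu\in\Gamma$ we have $\ch L_\frl(\nu)=\sum_{w\in W_\mu}\sgn(w)\ch M_\frl(w.\nu)$. So the composition factors of $V\otimes L_\frl(\nu)$ are of the form $L_\frl(\nu')$ with $\nu'\in\Gamma$. These modules have distinct central characters and no self-extensions in $\cO$. Hence $V\otimes L_\frl(\nu)$ is semisimple.

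By \cite{BG}, tensoring with $M_\frl(\mu)$ identifies the Harish-Chandra bimodules having the central character of $\mu$ on the right with a sum of blocks of $\cO$. Let $B_\nu$ be the simple bimodule corresponding to $L_\frl(\nu)$, so that $B_\mu=B$. Then $V\otimes B_\nu$ is a direct sum of bimodules $B_{\nu'}$, with the same multiplicities as $V\otimes L_\frl(\nu)$. Put $N_\nu=B_\nu\otimes_{U(\frl)}N$.

In each degree, $\Ind B\to\Coind B$ is a map between semisimple bimodules. So its image $L(B)$ is a direct summand of both, and $L(N')=L(B)\otimes_BN'$ for every $B$-module $N'$. Taking $N'=L_\frl(\mu)$, we read off the multiplicities of the $B_\nu$ in $L(B)$ from \eqref{eq:KW}. Taking $N'=N$, we then obtain
\begin{equation}\label{eq:coh}
[L(N)]=\sum_{w\in\hat W_\mu,\ w.\mu\in\Gamma}\sgn(w)\,[\Ind N_{w.\mu}].
\end{equation}
This holds in the Grothendieck group of $\frl$-modules graded by $L_0$ and $\h^f$, and the sum is finite in each degree.

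The character of $\Psi(M)$ depends only on the class of $M$ in this group. Indeed, the iteration in the proof of Theorem \ref{thm:exact} writes $[M]=\sum\pm[\Ind N_j]$ with $\ch\Psi(M)=\sum\pm\ch\Psi(\Ind N_j)$. Induction multiplies classes by an invertible series, so $[M]$ determines $\sum\pm[N_j]$. We may therefore apply \eqref{eq:verma} to each term of \eqref{eq:coh}.

\emph{Step 2: the dimensions.}
Put $P(\nu)=\dim\Hf(N_\nu)$ for $\nu\in\Gamma$. Extend $P$ to a function on $\mu+Q$ which is anti-invariant under the dot action of $W_\mu$. Filtering $V$ by trivial $\n$-modules gives $\dim\Hf(V\otimes N_\nu)=\dim V\cdot P(\nu)$. By the decomposition in Step 1, this reads
\[\sum_{\beta}\dim V_\beta\cdot P(\nu+\beta)=\dim V\cdot P(\nu).\]
Both sides are anti-invariant, so the identity holds on all of $\mu+Q$.

Thus $P$ is killed by the augmentation ideal of $\C[Q]^{W_\frl}$. The quotient of $\C[Q]$ by this ideal is finite dimensional and is supported at the identity of the torus. It follows that $P$ is a polynomial in $\nu+\rho$, and that it is killed by the Laplacian. Being anti-invariant, it is divisible by $\pi_\mu$.

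Let $P_{\mathrm{top}}$ be its top homogeneous component. Since $P\ge0$ on $\Gamma$, the product $P_{\mathrm{top}}\pi_\mu$ is nonnegative on one chamber of $W_\mu$, and hence everywhere. So its integral over the unit sphere is positive. Harmonic polynomials of different degrees are orthogonal, so $P$ and $\pi_\mu$ have the same degree. Therefore
\[P(\nu)=\dim E\cdot\pi_\mu(\nu+\rho)/\pi_\mu(\mu+\rho).\]

\emph{Step 3.}
We have shown that $R_f\ch\bL(E)$ is the sum of $\sgn(w)P(w.\mu)\mathbf e_{w.\mu}$ over the $w$ in \eqref{eq:coh}. For $z\in\h^f$, this summand is invariant under left multiplication of $w$ by $W_\mu$. So we may sum over all of $\hat W_\mu$ and divide by $|W_\mu|$. Comparing with \eqref{eq:KW} gives the result.
\end{proof}

\subsection{The modular action}
Let $g\in SL(2,\Z)$ have bottom row $(c,d)$, and put $j=c\tau+d$. For a quadratic form $m$, set
\[(Z|_mg)(z,\tau)=e^{-\pi ic\,m(z)/j}\,Z(z/j,g\tau).\]
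The space $\V$ is stable under this action for $m(z)=k(z,z)$, with explicit matrices \cite{KW89,AvE1}. We write $Z|g$ in this case. The action commutes with that of $W$ on the variable $z$.

Let $\upsilon$ be the multiplier defined by $\eta(g\tau)=\upsilon(g)j^{1/2}\eta(\tau)$. On $\h^f$, put
\[m_f(z)=\kappa(z,z)-\sum_\beta\beta(z)^2,\]
with $\beta$ as in $R_f$. Let $\V_f=(\cS_f\otimes\V)^{\sgn}$ be the sign component for $W_\frl$.

\begin{thm}\label{thm:mod}
The map $\Theta$ factors through the projection to $\V_f$, and
\[\Theta(\pi\otimes Z)|_{m_f}\,g=\upsilon(g)^{\dim\g-\dim\g^f}\;\Theta(\pi\otimes Z|g).\]
The characters of $\Irr(\cW_k)$ span $\Theta(\V_f)$ in each of the following cases.
\begin{enumerate}
\item[(a)] $f$ is regular in $\frl$. In this case $\V_f=\V^{\sgn}$ is the complexified Grothendieck group of $\Irr(\cW_k)$, and $\Theta$ is the character map.
\item[(b)] $f$ is distinguished in $\g$ and lies in $\OO_k$.
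\end{enumerate}
\end{thm}

\begin{proof}
The group $W_\frl$ fixes $\h^f$ pointwise and acts on $R$ by the sign. This gives the first claim.

The function $R$ transforms with weight $\ell/2$, multiplier $\upsilon^{\dim\g}$ and index $h^\vee(z,z)$. So
\[(RZ)(z/j,g\tau)=\upsilon(g)^{\dim\g}j^{\ell/2}e^{\pi ic\kappa(z,z)/j}\,(R\cdot Z|g)(z,\tau).\]
Write $z=z'+z''$ with $z'\in\h\cap[\frl,\frl]$ and $z''\in\h^f$. Apply $\partial_\pi$ and set $z'=0$. On the left this produces a factor $j^{-d_f}$. On the right the factor $e^{\pi ic\kappa(z',z')/j}$ may be replaced by $1$. Indeed $\pi$ is harmonic, so $\partial_\pi$ applied to any multiple of $(z',z')$ vanishes at $z'=0$.

The function $R_f$ transforms with weight $\frac12\dim\frl^f=\ell/2+d_f$, multiplier $\upsilon^{\dim\g^f}$ and index $\sum_\beta\beta(z)^2$. Dividing by it gives the transformation law.

By \eqref{eq:KW}, the function $\ch_\mu$ is fixed by $W_\mu$. If $w\in W_\frl$ keeps $\Phi_\mu\cap\Phi_+$ positive, then $w.\mu$ is admissible and $w\ch_\mu=\sgn(w)\ch_{w.\mu}$. Hence
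\[\V\simeq\bigoplus_{[\mu]}\Ind_{W_\mu}^{W_\frl}\C,\qquad
\V_f\simeq\bigoplus_{[\mu]}\{\pi\in\cS_f\mid\pi\text{ is anti-invariant under }W_\mu\}.\]
An anti-invariant polynomial is divisible by $\pi_\mu$. Suppose that $\deg\pi_\mu\ge d_f$ for all $\mu$. Then the summand of $[\mu]$ is $\C\pi_\mu$ if $\OO_\mu=\OO_f$, and is zero otherwise. So the characters span $\Theta(\V_f)$, by Corollary \ref{cor:fixed} and Theorem \ref{thm:char}.

In case (a) the inequality holds because $d_f=0$, and the nonzero summands correspond bijectively to $\Irr(\cW_k)$. In case (b), $\frl=\g$ and $J_\mu\supset I_k$. The variety of $I_k$ is $\overline{\OO}_k$ \cite[Theorem 9.5]{A4}, so $\OO_\mu\subset\overline{\OO}_f$. As $\deg\pi_\mu$ is the dimension of the Springer fibre over $\OO_\mu$, it is at least $d_f$.
\end{proof}

\begin{rk}
At a boundary level, Theorem B of \cite{SXY} identifies $\V$ with Cherednik's perfect representation of the double affine Hecke algebra. Theorem \ref{thm:mod}(a) then gives an unconditional form of their Theorem D, and the general case replaces the sign representation of $W_\frl$ by $\cS_f\otimes\sgn$.

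The isomorphism in their Theorem D has to be read on the Grothendieck group, because $\Theta$ need not be injective. For example, let $\g=\mathfrak{sl}_3$, $\kappa=3/7$ and $f$ principal. Two of the five simple modules are exchanged by the diagram automorphism, and so have the same character.
\end{rk}

\end{document}
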